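\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Vol}{\operatorname{Vol}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Minimal hypersurfaces in a half-space of $\R^4$ of small density at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a connected properly immersed minimal hypersurface in a half-space of $\R^4$ whose density at infinity is less than three is a hyperplane or a catenoid. Nothing is assumed about its topology, its curvature or its ends. The result extends to every codimension. It is false in dimension $n\geq4$, where we show that every other example has tilt-excess of at least linear growth, and this rate is attained. We first obtain a Green type formula for the height. We then combine Alexandrov reflection with a balancing inequality for vertical hyperplanes, which requires no asymptotic expansion and rules out infinitely many necks.
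\end{abstract}

{\small\textbf{\textit{Keywords---}} minimal hypersurface, catenoid, half-space theorem, density at infinity, Alexandrov reflection.}

\section{Introduction}

The catenoid is determined by very little information at infinity. Schoen \cite{Sc} proved, in every dimension, that a connected minimal hypersurface with two ends is a catenoid, provided that both ends are regular at infinity. This means that each end is a graph of bounded slope with a prescribed asymptotic expansion. Collin \cite{Co} removed this proviso for properly embedded surfaces of finite topology in $\R^3$. Meeks conjectured that a bound on the area could replace all such hypotheses: a connected properly immersed minimal surface in $\R^3$ with density at infinity less than three should be a plane, a catenoid or a singly periodic Scherk surface. Meeks and Wolf \cite{MW} proved this for surfaces with an infinite symmetry group, and Bi \cite{Bi} has recently proved it in general.

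In this paper we consider the corresponding problem for minimal submanifolds $\Sigma^n$, $n\geq3$, that are confined to a half-space or a slab. The density at infinity is
\[
\Theta=\lim_{R\to\infty}\frac{\Vol(\Sigma\cap B_R)}{\omega_nR^n},
\]
where $\omega_n$ is the volume of the unit ball of $\R^n$. In $\R^3$, the theorem of Hoffman and Meeks \cite{HM} says that planes are the only connected proper minimal surfaces in a half-space. For $n\geq 3$ the catenoid lies in a slab, and one must ask what else does.

Colding and Minicozzi \cite{CM26} showed that a proper minimal submanifold in a slab has finite integer density, and that its tilt satisfies a weighted integral bound. Density one characterizes the plane, so the first case to be understood is density two. Aryan and McWeeney \cite{AM} then studied hypersurfaces in a slab of $\R^4$. Among the connected, complete, embedded ones with bounded curvature, they proved that finite second Betti number is equivalent to finite total curvature, and that second Betti number one characterizes the catenoid. They point to unbounded curvature and to higher dimensions as cases that their methods do not reach. Like Schoen's theorem, their characterization passes through regularity at infinity.

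A density bound gives no such regularity in advance. A hypersurface of density two could consist of two sheets joined by infinitely many necks of uncontrolled size and shape. In $\R^5$ the set where the sheets are joined can indeed be unbounded, as the product of the three-dimensional catenoid with a line shows.

Our aim is to settle the case of density two in $\R^4$. We prove that \emph{a connected properly immersed minimal hypersurface in a half-space of $\R^4$ with $\Theta<3$ is a hyperplane or a catenoid} (Corollary \ref{cor:R4}). The same holds for three-dimensional submanifolds in a slab of any codimension. For $n\geq4$ we prove that any other example has tilt-excess at least $cR$ in $B_R$ for large $R$ (Theorem \ref{thm:class}). This is the growth of a catenoid times a line. We do not treat densities $\Theta\geq3$.

Several ingredients have precedents. Bi \cite{Bi} applies Schoen's reflection theorem in large cylinders whose boundaries avoid the necks, and excludes infinitely many necks by computing the force across a separating line. That computation uses a transformation special to surfaces. Aryan and McWeeney \cite{AM} use mean value inequalities to bound the volume near a given height, and they play the integral bound of \cite{CM26} against a logarithmic divergence. We use versions of both ideas in Sections \ref{sec:green} and \ref{sec:good}. The main new step is an exact inequality for the force across an \emph{arbitrary} vertical hyperplane, valid in all dimensions (Section \ref{sec:envelope}). It is related to the Alexandrov function and the balancing formula of Korevaar, Kusner and Solomon \cite{KKS}, and to the use of continuous Steiner symmetrization by Brock \cite{Br} and by Li, Yan and Yao \cite{LYY}.

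\subsection*{Organization of the paper}

Section \ref{sec:pre} recalls the results that we need and shows that finite density in a half-space forces confinement to a slab. In Section \ref{sec:green} we find the distribution of the height at infinity and derive the Green type formula. Section \ref{sec:alex} contains the reflection arguments and ends with a Schoen type theorem. The classification is deduced in Section \ref{sec:class}.

\section{Preliminaries}\label{sec:pre}

Throughout, $n\geq3$ and $\Sigma$ is a connected $n$-manifold without boundary, properly and minimally immersed in $\R^n\times\R^k$, with $\Theta<\infty$. Integrals over $\Sigma$ are taken with multiplicity. We write $x=(x',h)$ and call $h=(h_1,\dots,h_k)$ the \emph{height}. The \emph{tilt} is
\[
E=\sum_{j=1}^k|\nabla^\Sigma h_j|^2 .
\]
Each $h_j$ is harmonic on $\Sigma$, so $\Delta_\Sigma|h|^2=2E$. Ambient balls are denoted by $B_r(p)$, and $D_r\subset\R^n$ is the open ball of radius $r$ about the origin.

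\subsection{Density and mean values}

For $f\in C^2(\Sigma)$ put
\[
A_f(p,r)=\frac1{\omega_nr^n}\int_{\Sigma\cap B_r(p)}f .
\]
The mean value formula \cite[Proposition 1.15]{CM11} states that, for $0<r<t$,
\begin{equation}\label{eq:mv}
\begin{split}
A_f(p,t)-A_f(p,r)={}&\frac1{\omega_n}\int_{\Sigma\cap B_t(p)\setminus B_r(p)}f\,\frac{|(x-p)^\perp|^2}{|x-p|^{n+2}}\\
&+\frac1{2\omega_n}\int_r^t\tau^{-n-1}\int_{\Sigma\cap B_\tau(p)}(\tau^2-|x-p|^2)\,\Delta_\Sigma f\;d\tau .
\end{split}
\end{equation}
We use the following consequences.
\begin{itemize}
\item[(i)] $\Vol(\Sigma\cap B_r(p))\leq\Theta\omega_nr^n$ for all $p$ and $r$, and $\int_\Sigma|x^\perp|^2|x|^{-n-2}<\infty$.
\item[(ii)] If $f\geq0$ is subharmonic, then $A_f(p,r)$ is nondecreasing in $r$, and $f(p)\leq A_f(p,r)$ for $p\in\Sigma$.
\item[(iii)] If a point has at least $\Theta$ preimages in $\Sigma$, then $\Sigma$ is a cone with that vertex.
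\end{itemize}
Fubini's theorem in the last term of \eqref{eq:mv} produces the kernels
\begin{equation}\label{eq:kernel}
\begin{split}
\frac12\int_\rho^\infty\tau^{-n-1}(\tau^2-\rho^2)\,d\tau&=\frac{\rho^{2-n}}{n(n-2)},\\
\int_{\max(1,\rho)}^\infty\tau^{-n-1}(\tau^2-\rho^2)\,d\tau&\asymp(1+\rho)^{2-n},
\end{split}
\end{equation}
where $\asymp$ means that the ratio is bounded above and below by positive constants depending on $n$.

\subsection{Regularity and reflection}

We need two classical theorems about hypersurfaces of $\R^{n+1}=\R^n\times\R$, in the following special forms.

\begin{theorem}[Allard, \cite{Al,Si}]\label{thm:allard}
There are $\varepsilon_0,\gamma\in(0,1)$ and $C_0$, depending only on $n$, with the following property. Let $S$ be a minimal hypersurface properly embedded in $B_r(p)$, with $p\in S$ and $\Vol(S)\leq(1+\varepsilon_0)\omega_nr^n$. Then $S\cap B_{\gamma r}(p)$ lies in the graph of a $1$-Lipschitz function over the tangent hyperplane at $p$, and its second fundamental form has norm at most $C_0/r$.
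\end{theorem}

\begin{theorem}[Schoen, Theorem 1 in \cite{Sc}]\label{thm:schoen}
Let $S$ be a compact embedded minimal hypersurface with interior in $D_R\times\R$, whose boundary consists of the graphs of two smooth functions $\varphi_-<\varphi_+$ on $\partial D_R$. Suppose that $\varphi_-<t<\varphi_+$ and $\varphi_++\varphi_-\leq2t$. Then $S\cap\{h>t\}$ is a graph, with no vertical tangent hyperplane at interior points. Moreover, if two points of $S$ on one vertical line have heights $h_-<t<h_+$, then $h_++h_-\leq2t$.
\end{theorem}

We also use unique continuation: two connected properly embedded minimal hypersurfaces that share a nonempty open subset coincide, since both are real analytic.

\subsection{Confinement to a slab}

\begin{lemma}\label{lem:growth}
Let $f\in C^2(\Sigma)$ satisfy $0\leq f\leq C(1+|x|^2)$, $\Delta_\Sigma f\geq0$ and $\int_\Sigma(1+|x|)^{2-n}\Delta_\Sigma f<\infty$. Then $f$ is bounded.
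\end{lemma}

\begin{proof}
Write $A(r)=A_f(0,r)$. By (ii), for $p\in\Sigma\cap B_r$,
\begin{equation}\label{eq:sup}
f(p)\leq A_f(p,r)\leq2^nA(2r).
\end{equation}
By (i) we can fix $r_0\geq1$ such that
\[
\frac{2^n}{\omega_n}\int_{\Sigma\setminus B_{r_0}}\frac{|x^\perp|^2}{|x|^{n+2}}\leq\frac18 .
\]
Apply \eqref{eq:mv} between $r_0$ and $r>r_0$. By \eqref{eq:sup}, the first term on the right is at most $A(2r)/8$. By \eqref{eq:kernel}, the second is bounded independently of $r$. Hence $A(r)\leq C_1+A(2r)/8$ for all $r>r_0$, and therefore
\[
A(r)\leq2C_1+8^{-j}A(2^jr)\qquad\text{for all }j\geq1 .
\]
Since $A(2^jr)=O(4^j)$, we obtain $A(r)\leq2C_1$. Now \eqref{eq:sup} bounds $f$.
\end{proof}

Part (b) of the next result is due to Colding and Minicozzi \cite{CM26}. Its proof is short when $\Theta<\infty$ is known, so we include it.

\begin{lemma}\label{lem:slab}
Consider the condition
\begin{equation}\label{eq:dini}
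\int_\Sigma(1+|x|)^{2-n}E<\infty .
\end{equation}
\begin{itemize}
\item[(a)] If all $h_j\geq0$, or if \eqref{eq:dini} holds, then $h$ is bounded.
\item[(b)] If $h$ is bounded, then \eqref{eq:dini} holds and $\Theta$ is an integer.
\end{itemize}
\end{lemma}

\begin{proof}
For (a), apply Lemma \ref{lem:growth} to each $f=h_j$ in the first case and to $f=|h|^2$ in the second.

For (b), use \eqref{eq:mv} with $f=|h|^2$, $p=0$, $r=1$ and $t\to\infty$. The left side is bounded and both terms on the right are nonnegative, so \eqref{eq:kernel} gives \eqref{eq:dini}. By Allard's compactness theorem, the dilations $R^{-1}\Sigma$ subconverge as $R\to\infty$ to a stationary integral varifold. It is supported in $\R^n\times\{0\}$. By the constancy theorem \cite{Si} it is an integer multiple of this plane, and the multiple is $\Theta$.
\end{proof}

\section{A Green type formula for the height}\label{sec:green}

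Assume that $h$ is bounded, and let $K\subset\R^k$ be the closed convex hull of $h(\Sigma)$. Define measures $\nu_R$ on $K$ by $\int\varphi\,d\nu_R=A_{\varphi(h)}(0,R)$. Fix a sequence $R_j\to\infty$ along which they converge weakly to a measure $\nu$. Its total mass is $\Theta$.

Let $\varphi\geq0$ be convex on $\R^k$. Then, for $p\in\Sigma$ and $r>0$,
\begin{equation}\label{eq:convex}
\varphi(h(p))\leq A_{\varphi(h)}(p,r)\leq\int\varphi\,d\nu .
\end{equation}
Indeed, by approximation we may take $\varphi$ smooth, and then $\varphi(h)$ is subharmonic. The first inequality is (ii). For the second, increase $r$ to $R_j-|p|$, use $B_{R_j-|p|}(p)\subset B_{R_j}$, and let $j\to\infty$.

\begin{lemma}\label{lem:polytope}
The set $K$ is a polytope with at most $\Theta$ vertices, and $\nu(\{z\})\geq1$ for each vertex $z$.
\end{lemma}

\begin{proof}
Let $z$ be an exposed point of $K$, so that some linear function $\ell$ attains its maximum on $K$ only at $z$. Put
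\[
\varphi_\varepsilon=\varepsilon^{-1}(\ell-\ell(z)+\varepsilon)_+ .
\]
Since $\sup_\Sigma\ell(h)=\ell(z)$, inequality \eqref{eq:convex} gives $\int\varphi_\varepsilon\,d\nu\geq1$. On $K$ we have $0\leq\varphi_\varepsilon\leq1$, and $\varphi_\varepsilon$ tends to the indicator function of $\{z\}$ as $\varepsilon\to0$. Thus $\nu(\{z\})\geq1$, and there are at most $\Theta$ exposed points. By Straszewicz's theorem \cite{Sch}, $K$ is the closed convex hull of its exposed points.
\end{proof}

\begin{theorem}\label{thm:green}
Suppose that $h$ is bounded, $\Theta<3$, and $\Sigma$ is not a plane. Then $\Theta=2$. After a translation, a dilation and a rotation of $\R^k$, $\Sigma$ is an embedded hypersurface of $\R^n\times\R$ with
\[
-1<h<1,\qquad \nu=\delta_1+\delta_{-1}.
\]
Moreover, for every $p\in\Sigma$,
\begin{equation}\label{eq:green}
1-h(p)^2+\frac1{\omega_n}\int_\Sigma(1-h^2)\frac{|(x-p)^\perp|^2}{|x-p|^{n+2}}
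=\frac{2}{n(n-2)\omega_n}\int_\Sigma\frac{E}{|x-p|^{n-2}} .
\end{equation}
\end{theorem}

\begin{proof}
If $K$ were a point, $\Sigma$ would be a connected covering of a plane, hence a plane. So $K$ is a segment by Lemma \ref{lem:polytope}, and we normalize it to be $[-1,1]$. The strong maximum principle gives $|h|<1$. Both endpoints have mass at least one, and $\Theta$ is an integer less than three. Hence $\Theta=2$ and $\nu=\delta_1+\delta_{-1}$.

If $\Sigma$ had a double point, it would be a cone by (iii). A cone in a slab has constant height, so $\Sigma$ is embedded.

Finally take $f=1-h^2$, for which $\Delta_\Sigma f=-2E$ and $\int(1-z^2)\,d\nu(z)=0$. Then $A_f(p,r)\to f(p)$ as $r\to0$, and $A_f(p,R_j-|p|)\to0$ as $j\to\infty$. Formulas \eqref{eq:mv} and \eqref{eq:kernel} give \eqref{eq:green}.
\end{proof}

\section{Alexandrov reflection without regularity at infinity}\label{sec:alex}

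In this section $\Sigma\subset\R^n\times(-1,1)$ is as in Theorem \ref{thm:green}, and we assume that
\begin{equation}\label{eq:sublinear}
\liminf_{R\to\infty}\frac1R\int_{\Sigma\cap B_R}E=0 .
\end{equation}
When $n=3$ this is automatic, by \eqref{eq:dini} and dominated convergence. All these assumptions are invariant under isometries of the horizontal factor $\R^n$.

\subsection{Cylinders that avoid the necks}\label{sec:good}

\begin{lemma}\label{lem:top}
There is $\delta_0\in(0,1/2)$ such that $\Sigma\cap\{h>1-\delta_0\}$ is the graph of a smooth function $u$ on an open set $U\subset\R^n$, with $|\nabla u|\leq1$. The same holds for $\Sigma\cap\{h<-1+\delta_0\}$.
\end{lemma}

\begin{proof}
Fix $r_0\in(0,1/4)$ with $(1-2r_0)^{-1}\leq1+\varepsilon_0$, and let $p\in\Sigma$ satisfy $h(p)>1-r_0$. We have $h>1-2r_0$ on $B_{r_0}(p)$. Inequality \eqref{eq:convex} with $\varphi(z)=z_+$ therefore gives
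\[
(1-2r_0)\Vol(\Sigma\cap B_{r_0}(p))\leq\omega_nr_0^n .
\]
So Theorem \ref{thm:allard} applies in $B_{r_0}(p)$.

Follow the unit speed geodesic leaving $p$ in the direction of $\nabla^\Sigma h$. For $0\leq t<\gamma r_0$, the curvature bound gives
\[
1>h(p)+t|\nabla^\Sigma h(p)|-\frac{C_0t^2}{2r_0}.
\]
Taking $t$ to be a small fixed multiple of $|\nabla^\Sigma h(p)|$, we obtain $E(p)\leq C(1-h(p))$ with $C=C(n)$. Choose $\delta_0<\gamma r_0$ so small that $E\leq1/100$ on $\{h>1-\delta_0\}$. This part of $\Sigma$ is then locally a graph with slope at most one.

Suppose that two of its points $p\neq q$ lie on one vertical line. Then $q\in B_{\gamma r_0}(p)$, and the component of $q-p$ tangent to $\Sigma$ at $p$ has length at most $|q-p|/10$. This contradicts the Lipschitz bound in Theorem \ref{thm:allard}. The lower part is treated in the same way.
\end{proof}

\begin{definition}
Let $0<\delta<\delta_0$. A radius $R$ is \emph{$\delta$-good} if $\Sigma\cap\{|x'|=R\}$ consists of exactly two graphs over $\partial D_R$, one in $\{h>1-\delta\}$ and one in $\{h<-1+\delta\}$, and if
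\[
\int_{\partial D_R}|\nabla u|^2\leq\delta .
\]
\end{definition}

\begin{lemma}\label{lem:good}
For every $\delta\in(0,\delta_0)$ there are arbitrarily large $\delta$-good radii.
\end{lemma}

\begin{proof}
Put
\[
\Sigma_R=\Sigma\cap\{R/2\leq|x'|\leq4R\},\qquad \mathcal E(R)=\int_{\Sigma_R}E .
\]
Let $L(R)=\log R$ if $n=3$, and $L(R)=1$ if $n\geq4$. We have
\begin{equation}\label{eq:L}
\liminf_{R\to\infty}L(R)\,\mathcal E(R)/R=0 .
\end{equation}
For $n\geq4$ this follows from \eqref{eq:sublinear}. For $n=3$, condition \eqref{eq:dini} gives $\sum_j2^{-j}\mathcal E(2^j)<\infty$, and \eqref{eq:L} follows because $\sum_j1/j$ diverges.

Call $r\in[R,2R]$ \emph{bad} if some $p\in\Sigma$ has $|p'|=r$ and $|h(p)|\leq1-\delta$. For such a point, \eqref{eq:green} gives
\[
\int_\Sigma E\,|x-p|^{2-n}\geq c\delta,\qquad c=c(n)>0 .
\]
Since $E\leq1$, property (i) shows that $B_\rho(p)$ contributes at most $C\rho^2$ to this integral. Fix $\rho=\rho(\delta)$ with $C\rho^2\leq c\delta/4$. The part outside $\Sigma_R$ contributes at most $C\int_\Sigma E\,(R+|x|)^{2-n}$. By \eqref{eq:dini} and dominated convergence, this is less than $c\delta/4$ for large $R$. Hence every bad $r$ satisfies
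\[
\frac{c\delta}2\leq\int_{\Sigma_R}E\,\max\bigl(\rho,\bigl||x'|-r\bigr|\bigr)^{2-n}.
\]
Integrating in $r$, we see that the bad radii in $[R,2R]$ have measure at most $C(\delta)L(R)\mathcal E(R)$. Also, since $|\nabla u|\leq1$ on $U$,
\[
\int_R^{2R}\int_{U\cap\partial D_r}|\nabla u|^2\,dr\leq\sqrt2\,\mathcal E(R).
\]
By \eqref{eq:L}, there are arbitrarily large radii $r$ that are not bad and satisfy $\int_{U\cap\partial D_r}|\nabla u|^2\leq\delta$.

For such an $r$, consider the set of points of $\partial D_r$ lying below a point of $\Sigma\cap\{h>1-\delta\}$. It is open by Lemma \ref{lem:top}. It is closed because $\Sigma$ is proper and $r$ is not bad. For large $r$ it is nonempty: the function $h$ is positive somewhere in $\Sigma\cap\{|x'|<r\}$, hence somewhere in $\Sigma\cap\{|x'|=r\}$ by the maximum principle. So this set is all of $\partial D_r$. The same argument applies to the lower part, and $r$ is $\delta$-good.
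\end{proof}

\subsection{Reflection in horizontal hyperplanes}

\begin{lemma}\label{lem:bigraph}
The hypersurface $\Sigma$ is symmetric about $\{h=0\}$ and meets this hyperplane orthogonally. The part $\Sigma\cap\{h>0\}$ is the graph of a smooth function $u$ on an open set $\Omega\subset\R^n$. Extended by zero, $u$ is continuous on $\R^n$, and for each $R$,
\begin{equation}\label{eq:collar}
|D_R\cap\{0<u<\varepsilon\}|=O(\varepsilon^2)\qquad\text{as }\varepsilon\to0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $R$ be $\delta$-good. The boundary values of $\Sigma\cap\{|x'|\leq R\}$ satisfy $\varphi_-<\delta<\varphi_+$ and $\varphi_++\varphi_-<\delta$. So Theorem \ref{thm:schoen} applies with $t=\delta$. Let $\delta\to0$ and $R\to\infty$. We find that $\Sigma\cap\{h>0\}$ is a graph with no vertical tangent hyperplane, and that $h_++h_-\leq0$ whenever two points of $\Sigma$ on one vertical line have heights $h_-<0<h_+$.

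Reversing the sign of $h$ gives $h_++h_-\geq0$. Near a good cylinder, $\Sigma$ therefore coincides with its reflection in $\{h=0\}$. By unique continuation it is symmetric.

At a point of $\Sigma\cap\{h=0\}$ the tangent hyperplane is invariant under the reflection, so it is vertical or horizontal. If it were horizontal, $\Sigma$ would locally be the graph of a function equal to its own negative, and would be flat. So the intersection is orthogonal.

Since $\Sigma$ is closed, $u$ tends to zero at every point of $\partial\Omega$. Finally, $\Sigma\cap\{|x'|<R,\ 0<h<\varepsilon\}$ has volume $O(\varepsilon)$, and on it the vertical component of the unit normal is $O(\varepsilon)$. Projecting to $\R^n$ gives \eqref{eq:collar}.
\end{proof}

The function $u$ extends the one in Lemma \ref{lem:top}, so we use the same letter.

\subsection{The envelope associated with a vertical hyperplane}\label{sec:envelope}

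The set $\R^n\setminus\Omega$ could still be unbounded, and in that case vertical hyperplanes cannot be moved in from infinity. We work instead with one fixed vertical hyperplane. Choose coordinates $x'=(s,y)\in\R\times\R^{n-1}$ in which it is $\{s=0\}$. For $s\geq0$ define
\[
u_\pm(s,y)=u(\pm s,y),\qquad m(s,y)=\max_{|\sigma|\leq s}u(\sigma,y).
\]
We call $m$ the \emph{envelope} of $u$. It is continuous and nondecreasing in $s$, and $m\geq u_\pm$. Let $G=\{s>0,\ m>0\}$, an open subset of $\R^n$.

For $\xi\in\R^n$ put
\[
W(\xi)=\sqrt{1+|\xi|^2},\qquad Z(\xi)=W(\xi)\,e_1-\frac{\xi_1\,\xi}{W(\xi)},
\]
where $e_1$ is the direction of $s$. Write $W_{ij}$ for the Hessian of $W$, which is positive definite. The minimal surface equation is $W_{ij}(\nabla w)\,\partial_{ij}w=0$. For every smooth function $w$,
\begin{equation}\label{eq:divZ}
\dv Z(\nabla w)=-\partial_sw\;W_{ij}(\nabla w)\,\partial_{ij}w .
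\end{equation}
In particular $\dv Z(\nabla u)=0$ in $\Omega$, which expresses the conservation of force in the direction $e_1$. We also note that
\begin{equation}\label{eq:Z}
Z(\xi)\cdot\xi=\frac{\xi_1}{W(\xi)},\qquad |Z(\xi)-e_1|\leq2|\xi|^2,
\end{equation}
and that the first component $Z_1(\xi)$ is even in $\xi_1$.

\begin{lemma}\label{lem:envelope}
The envelope is locally semiconvex in $G$, and hence locally Lipschitz. Let it be differentiable at $(s,y)\in G$, and let $\sigma\in[-s,s]$ satisfy $u(\sigma,y)=m(s,y)$. Then
\begin{equation}\label{eq:grad}
\nabla m(s,y)=\bigl(|\partial_su|,\nabla_yu\bigr)(\sigma,y).
\end{equation}
If $\partial_sm(s,y)>0$, then $\sigma=\pm s$, so that $u_+$ or $u_-$ touches $m$ from below at $(s,y)$.
\end{lemma}

\begin{proof}
We have $m(s,y)=\max_{|\lambda|\leq1}u(\lambda s,y)$. Fix $(s_0,y_0)\in G$ and write $m(s_0,y_0)=2c$. Near this point the maximum may be restricted to those $\lambda$ with $u(\lambda s_0,y_0)\geq c$. The corresponding functions $u(\lambda s,y)$ only involve a compact subset of $\Omega$, so they are uniformly bounded in $C^2$. Their maximum is therefore semiconvex.

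If $|\sigma|<s$, then $\partial_su(\sigma,y)=0$, and the function $(\tilde s,\tilde y)\mapsto u(\sigma,\tilde y)$ touches $m$ from below at $(s,y)$. This gives \eqref{eq:grad}, with $\partial_sm=0$. If $\sigma=\pm s$, then $u_\pm$ touches $m$ from below. In this case $\nabla m=\nabla u_\pm$, and \eqref{eq:grad} follows from $\partial_sm\geq0$.
\end{proof}

\begin{lemma}\label{lem:sign}
The distribution $\mu=-\dv Z(\nabla m)$ is a nonnegative Radon measure on $G$.
\end{lemma}

\begin{proof}
We use the standard properties of semiconvex functions \cite[Chapter 6]{EG}. The distributional Hessian of $m$ is a matrix of measures whose singular part is nonnegative. The density $H$ of its absolutely continuous part is locally bounded below. At almost every point, $m$ has a second order Taylor expansion with Hessian $H$.

At such a point, either $\partial_sm=0$, or a solution $u_\pm$ of the minimal surface equation touches $m$ from below. In the second case $\nabla m=\nabla u_\pm$ and $H\geq\nabla^2u_\pm$. Consequently
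\begin{equation}\label{eq:ae}
\partial_sm\;W_{ij}(\nabla m)\,H_{ij}\geq0\qquad\text{almost everywhere in }G .
\end{equation}

Let $0\leq\phi\in C_c^\infty(G)$, and let $m^\varepsilon$ and $H^\varepsilon$ be standard mollifications of $m$ and $H$. On the support of $\phi$ we have $\partial_sm^\varepsilon\geq0$ and $\nabla^2m^\varepsilon\geq H^\varepsilon\geq-CI$. By \eqref{eq:divZ},
\[
\int Z(\nabla m^\varepsilon)\cdot\nabla\phi\geq\int\phi\;\partial_sm^\varepsilon\;W_{ij}(\nabla m^\varepsilon)\,H^\varepsilon_{ij}.
\]
The gradients $\nabla m^\varepsilon$ are uniformly bounded there, so the last integrand is uniformly bounded below. Also $\nabla m^\varepsilon\to\nabla m$ and $H^\varepsilon\to H$ almost everywhere. Dominated convergence on the left, and Fatou's lemma with \eqref{eq:ae} on the right, give $\int Z(\nabla m)\cdot\nabla\phi\geq0$.
\end{proof}

The envelope and $u$ exert the same force across $\{s=0\}$, and the force of $u$ is conserved. This bounds $\mu$ by a term on a distant sphere.

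\begin{lemma}[Balancing inequality]\label{lem:balance}
If $R$ is $\delta$-good, then
\[
\mu(G\cap D_R)\leq4\int_{\partial D_R}|\nabla u|^2 .
\]
Consequently $\mu=0$.
\end{lemma}

\begin{proof}
We use three continuous, piecewise linear cutoff functions:
\begin{itemize}
\item $\eta=\eta(|x'|)$ equals $1$ on $D_R$ and $0$ outside $D_{R+\kappa}$;
\item $\zeta=\zeta(s)$ equals $0$ for $s\leq\tau$ and $1$ for $s\geq2\tau$;
\item $\theta=\theta(z)$ equals $0$ for $z\leq\varepsilon$ and $1$ for $z\geq2\varepsilon$.
\end{itemize}
Each is linear in the intermediate range. Take $\varepsilon<1/4$, and take $\kappa<1$ so small that $u>1-\delta$ on the shell $S_\kappa=D_{R+\kappa}\setminus D_R$.

The functions $\eta\zeta\theta(m)$ and $\eta\zeta\theta(u)$ are Lipschitz, with compact support in $G$ and in $\Omega$ respectively. Test $\mu=-\dv Z(\nabla m)$ with the first and $\dv Z(\nabla u)=0$ with the second, and subtract. Using \eqref{eq:Z}, we obtain
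\[
\int\eta\zeta\theta(m)\,d\mu=I_1+I_2+I_3,
\]
where, with all integrals taken over $\{s>0\}$,
\begin{align*}
I_1&=\int\eta\,\zeta'\,\bigl[\theta(m)Z_1(\nabla m)-\theta(u)Z_1(\nabla u)\bigr],\\
I_2&=\int\eta\zeta\Bigl[\theta'(m)\frac{\partial_sm}{W(\nabla m)}-\theta'(u)\frac{\partial_su}{W(\nabla u)}\Bigr],\\
I_3&=\int\zeta\,\bigl[\theta(m)Z(\nabla m)-\theta(u)Z(\nabla u)\bigr]\cdot\nabla\eta .
\end{align*}

\emph{The term on the hyperplane.} The function $F=\theta(u)Z_1(\nabla u)$, extended by zero, is continuous on $\R^n$. By \eqref{eq:grad} and the evenness of $Z_1$, the bracket in $I_1$ equals $F(\sigma,y)-F(s,y)$ almost everywhere, for some $|\sigma|\leq s\leq2\tau$. By uniform continuity, $I_1\to0$ as $\tau\to0$ with $\varepsilon$ fixed.

\emph{The term at the necks.} We have $|\xi_1|\leq W(\xi)$ and $0\leq\theta'\leq1/\varepsilon$. Wherever $\partial_sm\neq0$, Lemma \ref{lem:envelope} gives $m=u_+$ or $m=u_-$. Hence, by \eqref{eq:collar},
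\[
|I_2|\leq\frac2\varepsilon\,\bigl|D_{R+1}\cap\{0<u<2\varepsilon\}\bigr|=O(\varepsilon),
\]
uniformly in $\tau$.

\emph{The term on the sphere.} On $S_\kappa\cap\{s>0\}$ we have $\theta(m)=\theta(u)=1$ and $\nabla\eta=-\mathbf n/\kappa$, where $\mathbf n=x'/|x'|$ satisfies $\mathbf n_1>0$. Where $\partial_sm=0$,
\[
Z(\nabla m)\cdot\mathbf n=W(\nabla m)\,\mathbf n_1\geq\mathbf n_1 .
\]
Where $\partial_sm>0$, we have $\nabla m=\nabla u_+$ or $\nabla m=\nabla u_-$. In both cases \eqref{eq:Z} gives
\[
\bigl[Z(\nabla u)-Z(\nabla m)\bigr]\cdot\mathbf n\leq4|\nabla u_+|^2+2|\nabla u_-|^2 .
\]
Thus $I_3\leq4\kappa^{-1}\int_{S_\kappa}|\nabla u|^2$.

Let $\tau\to0$ and then $\varepsilon\to0$. Since $\mu\geq0$, monotone convergence yields
\[
\mu(G\cap D_R)\leq\frac4\kappa\int_{S_\kappa}|\nabla u|^2 .
\]
Letting $\kappa\to0$ proves the inequality. Its right side is at most $4\delta$. By Lemma \ref{lem:good} we may let $\delta\to0$ and $R\to\infty$, so $\mu=0$.
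\end{proof}

\subsection{A Schoen type theorem}

\begin{lemma}\label{lem:mirror}
For every horizontal direction, $\Sigma$ has a hyperplane of symmetry orthogonal to that direction.
\end{lemma}

\begin{proof}
Take the direction to be $e_1$. Choose $\delta<\delta_0$ with $u(0)<1-\delta$, and a $\delta$-good radius $R$. Apply Sard's theorem to the map $(s,y)\mapsto(y,u(s,y))$ on $\Omega$. It has a regular value $(y_0,z)$ with $|y_0|<R$ and
\[
u(0,y_0)<z<1-\delta .
\]
Let $(a,b)$ be the component of $\{s:u(s,y_0)<z\}$ that contains $0$. It is bounded, because $u>1-\delta$ on $\partial D_R$. At its endpoints $u=z>0$, and regularity gives
\[
\partial_su(a,y_0)<0<\partial_su(b,y_0).
\]
Translate the coordinate $s$ so that $a=-b$, and form the envelope with respect to the new hyperplane $\{s=0\}$. Lemma \ref{lem:balance} applies to it, since our assumptions are translation invariant.

The function $u(\cdot,y_0)$ is less than $z$ on $(-b,b)$ and is strictly monotone near both endpoints. Hence, on a small ball $V$ about $(b,y_0)$,
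\[
m=\max(u_+,u_-),\qquad\partial_su_+>0,\qquad\partial_su_->0 .
\]
The difference $w=u_+-u_-$ vanishes at the center of $V$. It solves a linear uniformly elliptic equation without zeroth order term. We claim that it vanishes near the center.

Suppose not, and take a point very close to the center at which $w\neq0$. The largest open ball about that point on which $w\neq0$ has its closure in $V$, and its boundary contains a zero $q$ of $w$. By Hopf's lemma, $\nabla w(q)\neq0$. Near $q$ the set $\Gamma=\{w=0\}$ is therefore a smooth hypersurface, with unit normal $\mathbf n=\nabla w/|\nabla w|$. We have $m=u_+$ on the side into which $\mathbf n$ points, and $m=u_-$ on the other side. Both functions solve the minimal surface equation, so near $q$,
\[
\mu=-\bigl[Z(\nabla u_+)-Z(\nabla u_-)\bigr]\cdot\mathbf n\;\mathcal H^{n-1}|_\Gamma .
\]
Put $\xi(t)=\nabla u_-+t\mathbf n$ for $0\leq t\leq|\nabla w|$. This segment joins $\nabla u_-$ to $\nabla u_+$, so $\xi_1(t)>0$. Differentiating the definition of $Z$ gives
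\[
\frac d{dt}\,Z(\xi(t))\cdot\mathbf n=-\xi_1(t)\,W_{ij}(\xi(t))\,\mathbf n_i\mathbf n_j<0 .
\]
Thus $\mu$ has positive density on $\Gamma$ near $q$, contradicting Lemma \ref{lem:balance}.

Hence $u_+=u_-$ on a nonempty open set where both are positive. By unique continuation, $\Sigma$ is symmetric about $\{s=0\}$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $\Sigma^n\subset\R^n\times\R^k$, $n\geq3$, be a connected properly immersed minimal submanifold with bounded height and $\Theta<3$. If \eqref{eq:sublinear} holds, then $\Sigma$ is a plane or a catenoid in an affine subspace of dimension $n+1$.
\end{theorem}

\begin{proof}
Suppose that $\Sigma$ is not a plane, and normalize it as in Theorem \ref{thm:green}. It is not invariant under any nonzero horizontal translation. Otherwise, for large $R$, the ball $B_R$ would contain at least $cR$ disjoint translates of a fixed piece of $\Sigma$ on which $E>0$, contrary to \eqref{eq:sublinear}.

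Compose the reflections given by Lemma \ref{lem:mirror} for $n$ mutually orthogonal directions. After moving the origin, we find that $\Sigma$ is invariant under $(x',h)\mapsto(-x',h)$. Let $e$ be any horizontal unit vector, and let $\{x'\cdot e=t\}$ be a hyperplane of symmetry. Then $\{x'\cdot e=-t\}$ is one too, and the two reflections compose to the translation by $4te$. So $t=0$.

It follows that $u$ is invariant under every linear reflection of $\R^n$, and so it is radial. On an annulus in $\Omega$, the minimal surface equation says that
\[
\frac{r^{n-1}u'(r)}{\sqrt{1+u'(r)^2}}
\]
is constant. The constant is not zero, since $\Sigma$ is not a plane. Thus $\Sigma$ contains an open piece of a catenoid, and equals that catenoid by unique continuation.
\end{proof}

\section{Classification for small density}\label{sec:class}

The region $\R^n\times[0,\infty)^k$ is a half-space when $k=1$. After a translation, it contains any set at bounded distance from $\R^n\times\{0\}$.

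\begin{theorem}\label{thm:class}
Let $\Sigma^n\subset\R^n\times[0,\infty)^k$ be a connected properly immersed minimal submanifold without boundary, with $\Theta<3$. Then:
\begin{itemize}
\item if $n=3$, $\Sigma$ is a plane or a catenoid;
\item if $n\geq4$, $\Sigma$ is a plane or a catenoid, or else
\[
\liminf_{R\to\infty}\frac1R\int_{\Sigma\cap B_R}E>0 .
\]
\end{itemize}
\end{theorem}

\begin{proof}
By Lemma \ref{lem:slab}, the height is bounded and \eqref{eq:dini} holds. For $n=3$ this implies \eqref{eq:sublinear}. For $n\geq4$, the last alternative is the negation of \eqref{eq:sublinear}. Theorem \ref{thm:main} gives both statements.
\end{proof}

\begin{corollary}\label{cor:R4}
A connected properly immersed minimal hypersurface without boundary in a half-space of $\R^4$, with density at infinity less than three, is a hyperplane or a catenoid.
\end{corollary}

The confinement can be replaced by a condition on the tilt alone.

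\begin{corollary}
Let $\Sigma^n\subset\R^n\times\R^k$ be a connected properly immersed minimal submanifold without boundary, with $\Theta<3$. Suppose that either
\[
n=3\ \text{ and }\ \int_\Sigma\frac{E}{1+|x|}<\infty,
\qquad\text{or}\qquad
n\geq4\ \text{ and }\ \int_{\Sigma\cap B_R}E=o(R).
\]
Then $\Sigma$ is a plane or a catenoid.
\end{corollary}

\begin{proof}
In both cases \eqref{eq:dini} and \eqref{eq:sublinear} hold. The height is bounded by Lemma \ref{lem:slab}(a), and Theorem \ref{thm:main} applies.
\end{proof}

\begin{remark}
Let $\mathcal C^d\subset\R^{d+1}$ be the $d$-dimensional catenoid. For $n\geq4$, the product $\mathcal C^{n-1}\times\R$ is connected, lies in a slab and has density two. Since $\int_{\mathcal C^{n-1}}E$ is finite and positive, the tilt-excess of the product in $B_R$ is asymptotic to a positive multiple of $R$. Thus Corollary \ref{cor:R4} fails in every higher dimension, and the linear rate in Theorem \ref{thm:class} is optimal. In $\R^4$, the product $\mathcal C^2\times\R$ has density two and height of logarithmic growth. So the half-space cannot be replaced by a region that widens logarithmically.

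Our argument uses that there are only two sheets, and it gives no classification for $\Theta\geq3$. In particular, we do not know whether $\int_\Sigma E$ is finite for every proper minimal hypersurface in a slab of $\R^4$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Al} W. K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. (2) \textbf{95} (1972), 417--491.

\bibitem{AM} S. Aryan and A. D. McWeeney, \emph{Topological half-space theorems for minimal hypersurfaces in $\R^4$}, arXiv:2607.05755.

\bibitem{Bi} Y. Bi, \emph{Minimal surfaces with density two at infinity}, arXiv:2611.08212.

\bibitem{Br} F. Brock, \emph{Continuous rearrangement and symmetry of solutions of elliptic problems}, Proc. Indian Acad. Sci. Math. Sci. \textbf{110} (2000), 157--204.

\bibitem{CM11} T. H. Colding and W. P. Minicozzi II, \emph{A Course in Minimal Surfaces}, Graduate Studies in Mathematics 121, American Mathematical Society, 2011.

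\bibitem{CM26} T. H. Colding and W. P. Minicozzi II, \emph{Minimal submanifolds confined in space}, arXiv:2605.15031.

\bibitem{Co} P. Collin, \emph{Topologie et courbure des surfaces minimales proprement plong\'ees de $\R^3$}, Ann. of Math. (2) \textbf{145} (1997), 1--31.

\bibitem{EG} L. C. Evans and R. F. Gariepy, \emph{Measure Theory and Fine Properties of Functions}, CRC Press, 1992.

\bibitem{HM} D. Hoffman and W. H. Meeks III, \emph{The strong halfspace theorem for minimal surfaces}, Invent. Math. \textbf{101} (1990), 373--377.

\bibitem{KKS} N. J. Korevaar, R. Kusner and B. Solomon, \emph{The structure of complete embedded surfaces with constant mean curvature}, J. Differential Geom. \textbf{30} (1989), 465--503.

\bibitem{LYY} Y. Y. Li, X. Yan and Y. Yao, \emph{Symmetry of hypersurfaces with ordered mean curvature in one direction}, Calc. Var. Partial Differential Equations \textbf{60} (2021), Paper No. 173.

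\bibitem{MW} W. H. Meeks III and M. Wolf, \emph{Minimal surfaces with the area growth of two planes: the case of infinite symmetry}, J. Amer. Math. Soc. \textbf{20} (2007), 441--465.

\bibitem{Sch} R. Schneider, \emph{Convex Bodies: The Brunn--Minkowski Theory}, 2nd ed., Cambridge University Press, 2014.

\bibitem{Sc} R. Schoen, \emph{Uniqueness, symmetry, and embeddedness of minimal surfaces}, J. Differential Geom. \textbf{18} (1983), 791--809.

\bibitem{Si} L. Simon, \emph{Lectures on Geometric Measure Theory}, Proc. Centre Math. Anal. Austral. Nat. Univ. 3, Canberra, 1983.

\end{thebibliography}

\end{document}
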